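\documentclass[12pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\p}{\partial}
\newcommand{\g}{\gamma}
\newcommand{\hh}{\mathfrak h}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\ord}{ord}

\begin{document}
\title{Local symmetries of finite type hypersurfaces in $\C^{n+1}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the stability groups of real analytic hypersurfaces of finite D'Angelo type in every dimension, without assuming pseudoconvexity. The group is compact unless the hypersurface is equivalent to a weighted homogeneous polynomial model, and it is linearizable unless this model is circular. In particular, local automorphisms are always determined by their 2-jets, and by their 1-jets except on circular models. As an application we prove the Bedford--Pinchuk conjecture for bounded pseudoconvex domains with real analytic boundary.
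\end{abstract}
\maketitle

\section{Introduction}

The purpose of this paper is to describe the stability group of a real analytic hypersurface $M\subset\C^{n+1}$ at any point through which $M$ contains no complex curve. These are the points of finite type in the sense of D'Angelo. They include all points of compact real analytic hypersurfaces.

For Levi nondegenerate hypersurfaces, the normal form of Chern and Moser \cite{CM} shows that local automorphisms are determined by 2-jets. By the work of Beloshapka and Loboda \cite{B,L}, 1-jets suffice unless $M$ is a hyperquadric. Kruzhilin and Loboda \cite{KL} proved that the stability group of a nonspherical strongly pseudoconvex hypersurface is linearizable.

At Levi degenerate points, a complete answer has been available in $\C^2$. There Ebenfelt, Lamel and Zaitsev \cite{ELZ} proved 2-jet determination at points of finite type. Kol\'a\v r \cite{Ko} classified the stability groups, and showed that they are linear in formal normal coordinates unless $M$ is equivalent to $v=|z|^k$.

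In higher dimension, Lamel and Mir \cite{LM} proved that the stability group at a point of finite D'Angelo type is a real algebraic group, parametrized by jets of an order which depends on $M$ and on the point. Explicit bounds are known when the model given by the Catlin multitype is holomorphically nondegenerate. See Kol\'a\v r, Meylan and Zaitsev \cite{KMZ}, Kol\'a\v r and Meylan \cite{KM2} and, for a sharp result in the pseudoconvex case, Kim and Kol\'a\v r \cite{KK}. That hypothesis can fail at points of finite type, as it does for $v=|z_1^2-z_2^3|^2+|z_2|^{8}$. For models containing complex curves there is no bound depending only on the dimension \cite{KM1}.

Proposition \ref{main} below extends the classification of \cite{Ko} to all dimensions, with finite type as the only hypothesis. Either the stability group is compact, or $M$ is biholomorphic to a weighted homogeneous hypersurface $v=P(z,\bar z)$. Nonlinearizable groups occur exactly when $P$ can be taken circular, and then the nonlinear symmetries form an explicit Heisenberg group. The optimal jet order is therefore two for circular models and one for all other hypersurfaces.

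The corresponding global question is the conjecture of Bedford and Pinchuk (see \cite{IK}). It predicts that a smoothly bounded domain with noncompact automorphism group is equivalent to a domain $|w|^2+P(z,\bar z)<1$ with circular $P$. They proved this for pseudoconvex real analytic domains in $\C^2$ and, assuming finite type, for pseudoconvex domains of Levi corank at most one and for convex domains \cite{BP1,BP2,BP3}. Zimmer \cite{Z} showed that a bounded pseudoconvex domain of finite type is a weighted homogeneous polynomial domain if its orbits accumulate at two or more boundary points. Proposition \ref{glob} proves the conjecture for all pseudoconvex domains with real analytic boundary. We do not treat boundaries which are merely smooth, nor nonpseudoconvex domains.

Section 2 fixes the notation and recalls the results we use. Section 3 deals with infinitesimal automorphisms whose linear part is nilpotent. We study their flows through jets of Segre varieties, as in \cite{BER1,ELZ,LM}. The main new tool is a degree estimate (Lemma \ref{deg}), suggested by the rescaling along orbits in \cite{BP1}, which produces a model for $M$. To show that $M$ equals this model we examine the first term by which they differ, as in \cite{B,L,Ko}, using the generalized Chern--Moser operator of \cite{KMZ}. Section 4 contains the classification, and Section 5 the application to domains.

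\section{Notation and preliminaries}

Let $M\subset\C^{n+1}$ be a real analytic hypersurface through $0$ which contains no complex curve through $0$. We write $Z=(z,w)\in\C^n\times\C$ and $w=u+iv$, and let $\zeta=(\chi,\tau)$ be the complexification of $\bar Z$. In normal coordinates \cite{BER1}, $M$ is given by $\rho(Z,\bar Z)=0$, where
\[
\rho(Z,\zeta)=\Theta(\chi,z,w)-\tau,\qquad \Theta(0,z,w)=\Theta(\chi,0,w)=w .
\]
A bar over a series conjugates its coefficients. Since $M$ is real,
\begin{equation}\label{real}
\bar\rho(\zeta,Z)=\varepsilon(Z,\zeta)\rho(Z,\zeta),\qquad \varepsilon(0,0)=-1 .
\end{equation}
The normalized order of contact of $M$ with curves through $0$ is bounded \cite{DA}. Hence
\begin{equation}\label{ft}
\rho(\g(s),\bar\g(s'))\not\equiv0
\end{equation}
for every nonconstant \emph{formal} curve $\g$ with $\g(0)=0$.

The Segre variety of a point $q$ is $Q_q=\{Z:\rho(Z,\bar q)=0\}$. Thus $Q_0=\{w=0\}$, and $0\in Q_q$ for $q\in Q_0$. We put
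\[
\Pi(z,\chi)=\Theta(\chi,z,0)=\sum_{|\alpha|\ge1}F_\alpha(z)\chi^\alpha .
\]
By \eqref{ft}, the origin is an isolated common zero of the $F_\alpha$. Consequently a formal vector field on $Q_0$, or on a submanifold of $Q_0$ through $0$, vanishes if it annihilates all $F_\alpha$.

The stability group $H_M$ consists of the germs of biholomorphisms which fix $0$ and preserve $M$. We use two known results.
\begin{itemize}
\item[(A)] For some $\ell$, the $\ell$-jet map is a homeomorphism of $H_M$ onto a real algebraic subgroup of the jet group. Moreover $h(Z)=\Psi(Z,j_0^\ell h)$ for $h\in H_M$, where $\Psi$ is real analytic, and holomorphic in $Z$, near $\{0\}\times j_0^\ell H_M$ \cite[Theorems 1.1, 1.2]{LM}.
\item[(B)] Every formal equivalence between $M$ and a real analytic hypersurface converges \cite{BER2}.
\end{itemize}
By (A), the Lie algebra $\hh$ of $H_M$ consists of the holomorphic vector fields $X$ with $X(0)=0$ and
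\begin{equation}\label{tan}
(X+\bar X)\rho=a\rho
\end{equation}
for some holomorphic $a(Z,\zeta)$. Here $\bar X$ acts on $\zeta$. Such a field is tangent to $Q_0$. We call it \emph{nilpotent} if its linear part is nilpotent. The Taylor coefficients of its flow $\Phi_t$ are then polynomials in $t$.

Any formal vector field $R$ vanishing at $0$ has a Jordan decomposition $R_s+R_n$, where $R_s$ is linear and diagonal in suitable formal coordinates. Both parts preserve every $R$-invariant ideal. A principal ideal which is invariant under commuting diagonal fields is generated by a joint eigenfunction.

Give $z_j,\bar z_j$ a weight $\mu_j>0$ and give $w,u,v$ weight $2$. The field $\p_{z_j}$ then has weight $-\mu_j$, and $\p_w$ has weight $-2$. Terms of weight greater than $k$ are denoted by $o_{wt}(k)$. A \emph{model} is a hypersurface
\[
M_P=\{v=P(z,\bar z)\},
\]
where $P$ is a real polynomial without pluriharmonic terms which is homogeneous of weight $2$ for some choice of the $\mu_j$. It is preserved by the dilations $\delta_r(z,w)=(r^{\mu_1}z_1,\dots,r^{\mu_n}z_n,r^2w)$, $r>0$. We call $P$ and $M_P$ \emph{circular} if every monomial of $P$ has weight $1$ in $z$ and weight $1$ in $\bar z$.

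For a circular model of finite type, the $1/\mu_j$ are integers and $P\ne0$ for $z\neq0$. After changing the sign of $w$ we may assume $P\ge0$. Let $z'\in\C^m$ be the variables of weight $1$ (possibly $m=0$), and $z''$ the others. Completing squares, we may assume
\begin{equation}\label{circ}
P=|z'|^2+P''(z'',\bar z'').
\end{equation}
The Levi form at $0$ has rank $m$. For $c\in\C^m$ and $d\in\R$ put $\Delta=1-2i\langle z',c\rangle-(d+i|c|^2)w$ and
\begin{equation}\label{heis}
n_{c,d}(z,w)=\Bigl(\frac{z'+cw}{\Delta},\ \frac{z_j''}{\Delta^{\mu_j}},\ \frac w\Delta\Bigr).
\end{equation}
This map multiplies $v-P$ by $|\Delta|^{-2}$. The maps $n_{c,d}$ form a Heisenberg group $\mathcal N_m$ of dimension $2m+1$. With $R=\sum\mu_jz_j\p_{z_j}$, its Lie algebra is spanned by
\[
S=w(R+w\p_w),\qquad S_c=w\,c\cdot\p_{z'}+2i\langle z',c\rangle(R+w\p_w).
\]

\section{Nonlinear local automorphisms}

This section is devoted to the following result.

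\begin{prop}\label{nil}
Let $X\in\hh$ be nonzero and nilpotent, with linear part $L$. Then $M$ is equivalent to a circular model. Moreover, $L$ vanishes on $T_0Q_0$, and one of the following holds:
\begin{itemize}
\item[(a)] $X$ vanishes on $Q_0$, and $\p_w^2(Xw)(0)$ is real and nonzero;
\item[(b)] $L\p_w$ does not lie in the kernel of the Levi form.
\end{itemize}
\end{prop}

We fix $X$ and begin with its flow on Segre varieties. Let $q\in Q_0$ be a zero of $X$ near $0$ at which the linear part $L_q$ is nilpotent; for instance $q=0$. By \eqref{tan},
\begin{equation}\label{flow}
\rho(\Phi_tZ,\bar\Phi_t\zeta)=\rho(Z,\zeta)\exp\int_0^ta(\Phi_{t'}Z,\bar\Phi_{t'}\zeta)\,dt' ,
\end{equation}
so $Q_q$ is invariant. For $Z\in Q_q$ define
\[
D_q(t,Z)=-\rho_\zeta(Z,\bar q)\,e^{-t\bar L_q}\p_\tau .
\]
This is a polynomial in $t$. Since $L_q$ takes values in $T_qQ_0$, we have $D_q(0,Z)=D_q(t,0)=1$. Differentiating \eqref{flow} at $\zeta=\bar q$ gives $D_q=\exp(-\int_0^ta(\Phi_{t'}Z,\bar q)\,dt')$. Hence
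\begin{equation}\label{coc}
D_q(t+t',Z)=D_q(t,Z)\,D_q(t',\Phi_tZ).
\end{equation}
In particular, if $D_q=1-t\varphi$ on an invariant submanifold, then on this submanifold
\begin{equation}\label{ric}
\varphi=a(\cdot,\bar q),\qquad X\varphi=\varphi^2 .
\end{equation}

Let $F^q_\alpha(Z)$ be the Taylor coefficients of $\Theta(\cdot,Z)$ at $\bar q$. They vanish at $Z=0$, and this common zero is isolated, because a common zero satisfies $\Theta(\cdot,Z)\equiv0$. For $Z\in Q_q$, the hypersurface $\tau=\Theta(\chi,\Phi_tZ)$ is the zero set of $\zeta\mapsto\rho(Z,\bar\Phi_{-t}\zeta)$. The Taylor coefficients of this function at $\bar q$ are polynomials in $t$ and in the $F^q_\beta(Z)$, and the coefficient of $\tau$ is $-D_q$. Solving for $\tau$, we obtain
\begin{equation}\label{rat}
D_q(t,Z)^{k_\alpha}\,F^q_\alpha(\Phi_tZ)=G_\alpha(t,Z),\qquad Z\in Q_q .
\end{equation}
Here $k_\alpha$ is a nonnegative integer, $G_\alpha$ is a polynomial in $t$ with holomorphic coefficients, and $G_\alpha(t,0)=0$.

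\begin{lem}\label{deg}
Let $\g$ be a holomorphic curve in $Q_q$ with $\g(0)=0$, and write $\Phi_t(\g(s))=\sum_{k\ge1}c_k(t)s^k$. If $D_q(t,\g(s))\equiv1$, then $X$ vanishes along $\g$. Otherwise let $\theta$ be the largest ratio $j/k$ among the monomials $t^js^k$ of $D_q(t,\g(s))-1$. Then $\deg c_k<\theta k$ for all $k$.
\end{lem}

\begin{proof}
Choose finitely many $\alpha$, a small ball $B\subset Q_q$ about $0$, and $\eta>0$ such that $\max_\alpha|F^q_\alpha|\ge\eta$ on $\p B$. Let $\theta_1$ be the largest ratio $j/k$ among the monomials of $D_q(t,\g(s))-1$ and of these $G_\alpha(t,\g(s))$, and let $\theta_1=0$ if there are none. The maximum exists, since $j$ is bounded and $k\ge1$.

Let $t$ be real, $|t'|\le|t|$ and $|s|\le c(1+|t|)^{-\theta_1}$, with a small constant $c>0$. At $(t',\g(s))$ we then have $|D_q-1|\le1/2$ and $G_\alpha=O(c)$. By analyticity, \eqref{rat} holds as long as the orbit stays in $B$. It follows that the orbit of $\g(s)$ does not reach $\p B$ before time $t$. Thus $\Phi_t\circ\g$ is holomorphic and uniformly bounded on this disc, and the Cauchy estimates give
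\[
\deg c_k\le\theta_1k .
\]
If $\theta_1=0$, then $X$ vanishes along $\g$, and $D_q\equiv1$ on $\g$. So assume $\theta_1>0$.

Give $s,s'$ weight $\theta_1$ and $t$ weight $-1$. All terms of $\Phi_t(\g(s))$ have nonnegative weight. Suppose that some have weight zero. Their sum is $\g_\infty(t^{\theta_1}s)$ for a nonconstant formal curve $\g_\infty$. Consider
\[
r=\rho\bigl(\Phi_t\g(s),\bar\Phi_t\bar\g(s')\bigr)\in\C[t][[s,s']].
\]
Its part of weight zero is $r_0=\rho(\g_\infty(t^{\theta_1}s),\bar\g_\infty(t^{\theta_1}s'))$. This is nonzero by \eqref{ft}, and it is divisible by $t$. Hence $\p_tr_0$ is the lowest weight part of $\p_tr$. By \eqref{tan} we have $\p_tr=Ar$, where $A\in\C[t][[s,s']]$ has only terms of nonnegative weight. Taking lowest weight parts gives $\p_tr_0=A_0r_0$ with $A_0\in\C[t][[s,s']]$. This is impossible, since $\p_tr_0$ vanishes at $t=0$ to lower order than $r_0$.

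Therefore $\deg c_k<\theta_1k$ for all $k$. By \eqref{rat}, all monomials of $G_\alpha(t,\g(s))$ now have positive weight. So the maximum $\theta_1$ is attained by a monomial of $D_q-1$. That is, $D_q\not\equiv1$ on $\g$ and $\theta_1=\theta$.
\end{proof}

We write $D=D_0$, and consider first the case when $D$ is linear in $t$.

\begin{lem}\label{lin}
Let $W\subset Q_0$ be an invariant complex submanifold through $0$ on which $D=1-t\varphi$, with $\varphi\not\equiv0$. Then there are formal coordinates $z_j$ on $W$ and positive weights $\mu_j$ such that, on $W$ and on $W\times\bar W$,
\[
X=\varphi R,\qquad R=\sum\mu_jz_j\p_{z_j},\qquad R\varphi=\varphi,\qquad \Pi=-2iP+o_{wt}(2).
\]
Here $P$ is circular and $P(y,\bar y)\neq0$ for $y\ne0$.
\end{lem}

\begin{proof}
Let $\g$ be a curve in $W$ through $0$. The coefficient of $t$ in $\Phi_t\circ\g$ is $X\circ\g$. By Lemma \ref{deg}, either $X\circ\g\equiv0$ or $\ord(X\circ\g)>\ord(\varphi\circ\g)$. By the valuative criterion for integral dependence and the normality of $W$, the field $R=X/\varphi$ is holomorphic. It vanishes at $0$, and $R\varphi=\varphi$ by \eqref{ric}.

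It follows that $\Phi_t(z)=\exp(rR)(z)$, where $e^{-r}=1-t\varphi(z)$. By \eqref{rat}, $F_\alpha(\exp(rR)z)$ is a Laurent polynomial in $e^r$ whose degree is bounded independently of $z$. So $F_\alpha|_W$ is a finite sum of eigenfunctions of $R$ with integer eigenvalues. Hence $R_nF_\alpha=0$ for all $\alpha$, and $R_n=0$. We choose formal coordinates in which $R=\sum\mu_jz_j\p_{z_j}$.

Let $\g$ be a nonconstant formal curve along which $R=\mu s\p_s$. By \eqref{ft}, we can write $\Pi(\g(s),\bar\g(s'))=g(s)s'^l+O(s'^{l+1})$ with $g\ne0$. We claim that
\begin{equation}\label{eig}
\mu sg'(s)=g(s).
\end{equation}
On $W\times\bar\g$ we have $(\varphi R+\bar\varphi\bar R)\Pi=a\Pi$, and $a(z,0)=\varphi(z)$. The operator $\bar\varphi\bar R$ raises the order in $s'$. If $\varphi\circ\g\not\equiv0$, we put $z=\g(s)$, and the coefficient of $s'^l$ gives \eqref{eig}.

If $\varphi\circ\g\equiv0$, the identity reads $\varphi R\Pi=a\Pi$ in $\C[[z,s']]$. Write $\varphi=\varphi'\varphi''$, where $\varphi'$ collects the prime factors vanishing on $\g$. By \eqref{ft}, none of these divides $\Pi(z,\bar\g(s'))$. Hence $a=\varphi'a'$, with $\varphi''R\Pi=a'\Pi$ and $a'(z,0)=\varphi''(z)$. Since $\varphi''\circ\g\not\equiv0$, we get \eqref{eig} as before.

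Applied to the coordinate axes, \eqref{eig} shows that each $1/\mu_j$ is a positive integer. So all monomials of $\Pi$ have weight at least $1$ in $z$ and, by \eqref{real}, also in $\chi$. The part of weight $2$ has the form $-2iP$ with $P$ circular; it is \eqref{real} that makes $P$ real.

Finally, let $y\ne0$ and $\g(s)=(y_js^{e\mu_j})$, where $e$ is a common denominator of the $\mu_j$. By \eqref{eig}, $g$ is a nonzero multiple of $s^e$. Hence $\Pi(\g(s),\bar\g(s'))$ has order $e$ in $s$. By \eqref{real} its order in $s'$ is the same, so $l=e$. Thus the coefficient $-2iP(y,\bar y)$ of $(ss')^e$ is nonzero.
\end{proof}

The next two lemmas identify the leading terms of $M$ and $X$. In both, $P$ is a circular polynomial of the form \eqref{circ} which is positive for $z\neq0$.

\begin{lem}\label{caseb}
If $X$ does not vanish on $Q_0$, then $L=0$ on $T_0Q_0$, and (b) holds. In suitable formal coordinates, $M$ is given by $v=P+o_{wt}(2)$, and $X=S_c+o_{wt}(1)$ with $c\ne0$.
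\end{lem}

\begin{proof}
Let $N$ be the restriction of $L$ to $T_0Q_0$, and put $\xi_j=L^j\p_w=N^{j-1}\xi_1$. Then
\[
D=1-\sum_{j\ge1}t^j\varphi_j,\qquad \varphi_j(z)=\frac{(-1)^j}{j!}\,\Pi_\chi(z,0)\,\bar\xi_j .
\]
Let $\ell(y,y')=\Pi_{z\chi}(0,0)(y,\bar y')$, a nonzero multiple of the Levi form. Then $d\varphi_j(0)$ is a nonzero multiple of $\ell(\cdot,\xi_j)$. Since $a(0,0)=0$, the quadratic terms of \eqref{tan} give $\ell(Ny,y')=-\ell(y,Ny')$.

Suppose $N\ne0$. Choose $k\ge2$ and $y$ with $N^k=0$ and $N^{k-1}y\ne0$. Then $\varphi_j=0$ for $j>k$. For the line $\g(s)=sy$, the polynomial $c_1(t)=e^{tN}y$ has degree $k-1$. By Lemma \ref{deg}, there is $j\le k$ with
\[
j>(k-1)\ord(\varphi_j\circ\g).
\]
Since $k\le2(k-1)$, this forces $\ord(\varphi_j\circ\g)=1$ and $j=k$. Thus $\ell(y,\xi_k)\ne0$.

Now $d\varphi_j(0)N^iy$ is a nonzero multiple of $\ell(y,\xi_{i+j})$. It vanishes for $i+j>k$ and is nonzero for $i+j=k$. So $d\varphi_1(0),\dots,d\varphi_k(0)$ are independent, and
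\[
W=\{\varphi_2=\dots=\varphi_k=0\}\subset Q_0
\]
is smooth. It is invariant by \eqref{coc}. The vector $y_0=N^{k-1}y$ is tangent to $W$, and
\[
d\varphi_1(0)y_0\neq0,\qquad \ell(y_0,y_0)=\pm\ell(y,N^{2k-2}y)=0 .
\]
Apply Lemma \ref{lin} to $W$, and let $y'$ be the component of $y_0$ in the variables of weight $1$. Since $\varphi_1$ has weight $1$, we have $y'\neq0$. Only variables of weight $1$ occur in the bilinear terms of $\Pi$ on $W\times\bar W$. Hence $\ell(y_0,y_0)=-2iP(y',\bar y')\ne0$, a contradiction.

So $N=0$ and $D=1-t\varphi$ on $Q_0$. By Lemma \ref{deg}, $\varphi\not\equiv0$. Lemma \ref{lin} with $W=Q_0$ shows that $M$ is given by $v=P+o_{wt}(2)$, and we normalize $P$ as in \eqref{circ}. From \eqref{tan} and \eqref{ric} we get $Xw=a(Z,0)w=(\varphi+O(w))w$. Since all $\mu_j\le1$, it follows that
\[
X=\varphi\,(R+w\p_w)+w\,c\cdot\p_{z'}+o_{wt}(1),
\]
where $c$ is the $z'$-component of $L\p_w$. The leading part of $X$ is a symmetry of $M_P$. Hence so is its difference with $S_c$, which is $\psi(R+w\p_w)$ with $\psi=\varphi-2i\langle z',c\rangle$. This means that $\operatorname{Im}(\psi\bar w)=0$ on $M_P$, so $\psi=0$. Since $\varphi\not\equiv0$, we get $c\ne0$, which is (b).
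\end{proof}

\begin{lem}\label{casea}
If $X$ vanishes on $Q_0$, then $L=0$, and (a) holds. In suitable formal coordinates, $M$ is given by $v=P+o_{wt}(2)$, and a real multiple of $X$ equals $S+o_{wt}(2)$.
\end{lem}

\begin{proof}
Write $X=wY$. On $\{\rho=0\}$ we use the coordinates $(Z,\chi)$, so that $\tau=\Theta$. There \eqref{tan} reads $wY\Theta+\Theta\,\bar Y\rho=0$. Since $w$ does not divide $\Theta$, there is a holomorphic function $b$ on $\{\rho=0\}$ with
\[
Y\Theta=b\,\Theta,\qquad \bar Y\rho=-wb .
\]
By \eqref{real}, $\bar b(\zeta,Z)=-\varepsilon\,b(Z,\zeta)$. In particular $b(0,0)$ is real. Setting $\chi=0$ gives $Yw=b(Z,0)w$. So $Y$ restricts to a field $R$ on $Q_0$, and
\begin{equation}\label{rpi}
R\Pi=b(z,0,\chi)\,\Pi .
\end{equation}
Thus $R$ preserves the ideal generated by the $F_\alpha$. Hence $Y(0)=R(0)=0$, and $L=0$.

Suppose that $b(0,0)=0$. Every $q\in Q_0$ is a zero of $X$, with $L_q=Y(q)\otimes dw$ and $L_q^2=0$. Therefore $D_q=1-t\,w\,b(Z,\bar q)$, and \eqref{ric} gives
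\[
Yb(Z,\bar q)=b(Z,\bar q)\bigl(b(Z,\bar q)-b(Z,0)\bigr),\qquad Z\in Q_q .
\]
At $Z=0$ this yields $b(0,\bar q)=0$ for all $q\in Q_0$. By the symmetry of $b$, we get $b(Z,0)=0$ for $Z\in Q_0$. Now \eqref{rpi} shows that $RF_\alpha$ lies in the ideal generated by the $F_\beta$ with $|\beta|<|\alpha|$.

Let $V_k\subset Q_0$ be the germ defined by the $F_\alpha$ with $|\alpha|\le k$, so that $V_0=Q_0$. Take the least $k$ with $V_k=\{0\}$. The germ $V_{k-1}$ is $R$-invariant and has positive dimension. The finite map $(F_\alpha)_{|\alpha|\le k}$ is constant on the orbits of $R$ in $V_{k-1}$. Hence $R$ vanishes on a curve $\Gamma$ through $0$. For $q\in\Gamma$ we have $L_q=0$ and $D_q\equiv1$, so $X$ vanishes on $Q_q$ by Lemma \ref{deg}. These varieties cover an open set, because $\Pi\not\equiv0$ on $Q_0\times\bar\Gamma$. So $X=0$, a contradiction.

This proves (a), and we rescale $X$ so that $b(0,0)=1$. Choose formal coordinates on $Q_0$ with $R_s=\sum\mu_jz_j\p_{z_j}$. By \eqref{rpi} and \eqref{real}, the ideal $(\Pi)$ is invariant under $R$ and $\bar R$. It therefore has a generator $\Pi_1$ with
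\[
R_s\Pi_1=\bar R_s\Pi_1=\Pi_1 .
\]
By \eqref{ft}, applied to the coordinate axes, each $1/\mu_j$ is a positive integer. So we may take $\Pi_1=-2iP$, with $P$ circular and $\Pi=\Pi_1+o_{wt}(2)$. By \eqref{ft} again, $P\ne0$ for $z\neq0$, and we normalize $P$ as in \eqref{circ}.

The quotient $R_n\Pi_1/\Pi_1$ has weight zero. It is thus constant, and it vanishes since $R_n$ is nilpotent. So $R_n$ annihilates the coefficients of $\Pi_1$ with respect to $\chi$. These have an isolated common zero, whence $R_n=0$. It follows that $X=w(R+w\p_w)+o_{wt}(2)$.
\end{proof}

It remains to remove the higher order terms of $M$. Put $r_P=v-P$, and let $\mathcal F=\C[z,\bar z,u]$, regarded as a space of functions on $M_P$. Let $\mathcal B\subset\mathcal F$ be spanned by the restrictions of $Yr_P$ and $\bar Yr_P$, where $Y$ runs over the polynomial holomorphic vector fields. This is the complexified image of the Chern--Moser operator.

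A polynomial symmetry $V$ of $M_P$, with $(V+\bar V)r_P=a_Vr_P$, acts on $\mathcal F$ by
\[
V\cdot f=(V+\bar V)f-a_Vf .
\]
This is a Lie algebra representation. It preserves $\mathcal B$, since $V\cdot(Yr_P)=[V,Y]r_P$. The field $E=R+2w\p_w$ acts by the scalar $\kappa$ on polynomials of weight $2+\kappa$. Constants lie in $\mathcal B$, so all eigenvalues of $E$ on $\mathcal H=\mathcal F/\mathcal B$ are greater than $-2$.

\begin{lem}\label{inj}
The fields $S$ and $S_c$, $c\ne0$, act injectively on each eigenspace of $E$ in $\mathcal H$ with positive eigenvalue.
\end{lem}

\begin{proof}
Let $f\in\mathcal H$ be nonzero, with $E\cdot f=\kappa f$ and $\kappa>0$.

Suppose $S\cdot f=0$. The fields $S,E,-\p_w$ form an $\mathfrak{sl}_2$-triple, and $\p_w$ acts locally nilpotently. So $f$ is a highest weight vector of a finite dimensional module. Then $\kappa$ is an integer and $-\kappa$ is an eigenvalue of $E$, which forces $\kappa=1$. Thus $f'=\p_w\cdot f$ is nonzero and $S\cdot S\cdot f'=0$.

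The class $f'$ is represented by a polynomial $\sum f_\alpha$, where $f_\alpha$ has weight $\alpha$ in $z$ and weight $\beta=1-\alpha$ in $\bar z$. Pluriharmonic terms lie in $\mathcal B$, so we may assume $0<\alpha<1$. Since $a_S=w+\bar w$, we have $S\cdot f_\alpha=-(\beta w+\alpha\bar w)f_\alpha$. Therefore
\[
S\cdot S\cdot f_\alpha=-\alpha\beta(w-\bar w)^2f_\alpha=4\alpha\beta P^2f_\alpha .
\]
On $M_P$ we have $w=u+iP$. Hence every monomial of an element of $\mathcal B$ has integer weight in $z$ or in $\bar z$. No monomial of $P^2f_\alpha$ has this property. So all $f_\alpha$ vanish, a contradiction.

Suppose next that $S_c\cdot f=0$, where we may take $|c|=1$. The field $T_c=ic\cdot\p_{z'}+2\langle z',c\rangle\p_w$ is a symmetry of $M_P$ of weight $-1$. A direct computation gives $[S_c,T_c]=2E$ and $[S,S_c]=0$. Using the triple $S_c,2E,T_c$ as above, we see that $E$ has only eigenvalues less than $2$ on the kernel of $S_c$. But $S\cdot f$ lies in this kernel, is nonzero by the first part, and has eigenvalue $\kappa+2$. This is again a contradiction.
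\end{proof}

\begin{proof}[Proof of Proposition \ref{nil}]
By Lemmas \ref{caseb} and \ref{casea}, only the equivalence of $M$ with $M_P$ remains to be shown. We may assume that the leading part of $X$ is $V=S$ or $V=S_c$. Suppose that $M$ is given by
\[
v=P+f(z,\bar z,u)+o_{wt}(2+\kappa),
\]
where $f$ is real and homogeneous of weight $2+\kappa$, with $\kappa>0$. Let $X'$ be the component of $X$ whose weight exceeds that of $V$ by $\kappa$. The terms of the corresponding weight in the tangency equation give
\[
V\cdot f=(X'+\bar X')r_P\quad\text{on }M_P .
\]
By Lemma \ref{inj}, $f\in\mathcal B$. Since $f$ is real, $f=(Y+\bar Y)r_P$ on $M_P$ for some field $Y$ of weight $\kappa$. The substitution $Z\mapsto Z+Y(Z)$ removes $f$, and it does not change the leading part of $X$. The weights form a discrete set, so by iteration we obtain a formal equivalence between $M$ and $M_P$. It converges by (B).
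\end{proof}

\section{Classification of stability groups}

We can now list all possibilities for $H_M$.

\begin{prop}\label{main}
Let $M\subset\C^{n+1}$ be a real analytic hypersurface of finite D'Angelo type at $0$. Then $M$ belongs to exactly one of the following classes.
\begin{enumerate}
\item $M$ is not equivalent to a model. Then $H_M$ is compact. In suitable holomorphic coordinates it is a subgroup of $U(n)\times\{\pm1\}$, acting linearly.
\item $M$ is equivalent to a model, but not to a circular one. Then $H_M=K\times\R^+$, and $H_M$ is linear in suitable holomorphic coordinates.
\item $M$ is equivalent to a circular model. Then $H_M=(K\times\R^+)\ltimes\mathcal N_m$, where $m$ is the rank of the Levi form at $0$.
\end{enumerate}
Here $\R^+$ is the group of dilations of the model, and $K$ is a compact group of weighted homogeneous maps $(z,w)\mapsto(f(z),\pm w)$. Local automorphisms are determined by their 2-jets in all cases. They are determined by their 1-jets if and only if $M$ is in class (1) or (2).
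\end{prop}

\begin{proof}
The action of $H_M$ on $T_0\C^{n+1}/T_0Q_0$ defines a real character $\lambda$. We first prove the following claim. \emph{If the linear part of $X\in\hh$ has real eigenvalues, not all zero, then $d\lambda(X)\neq0$ and $M$ is equivalent to a model.}

The field $X_s+\bar X_s$ preserves the ideal $(\rho)$, and $X_s$ preserves $Q_0$. So there are formal coordinates in which $Q_0=\{w=0\}$, $T_0M=\{v=0\}$ and $X_s=\sum\lambda_jz_j\p_{z_j}+\lambda_0w\p_w$, with $\lambda_0=d\lambda(X)$. Then $M$ is a graph $v=F(z,\bar z,u)$, where $F$ vanishes to second order, $F(z,0,0)=0$, and $(X_s+\bar X_s)F=\lambda_0F$. By \eqref{ft}, $F$ does not vanish on the $z_j$-axis. Hence $\lambda_0=m_j\lambda_j$ for some integer $m_j\ge2$. It follows that $\lambda_0\neq0$, and that $F$ is a polynomial in $z,\bar z$ of weight $2$ for the weights $\mu_j=2/m_j$. The claim follows from (B).

A noncompact real algebraic group contains the additive group or a split torus. Its Lie algebra therefore contains a nonzero element with real eigenvalues. If $M$ is not equivalent to a model, the claim and Proposition \ref{nil} exclude such elements, so $H_M$ is compact. By (A), its elements are defined on a common neighbourhood of $0$. Averaging $dh(0)^{-1}\circ h$ over $H_M$ linearizes the group. An invariant Hermitian form on $T_0Q_0$ and an invariant real line complementary to it in $T_0M$ give the form stated in (1).

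Now let $M=M_P$, with $P$ as in \eqref{circ} if $M$ is in class (3). By Proposition \ref{nil}, the nilpotent elements of $\hh$ are precisely those acting trivially on $T_0Q_0$ and on the quotient by it. So they form an ideal $\mathfrak u$, which is the Lie algebra of the unipotent radical $U$ of $H_M$. In class (2) we have $\mathfrak u=0$.

In class (3), consider the real linear map $\mathfrak u\to\C^m$ which sends $X$ to $L\p_w$ modulo the kernel of the Levi form. By Proposition \ref{nil}, the functional $X\mapsto\p_w^2(Xw)(0)$ is real and injective on the kernel of this map. Hence $\dim\mathfrak u\le2m+1$, and $U=\mathcal N_m$.

In both classes $H_M=G\ltimes U$, where $G$ is reductive and can be chosen to contain the dilations \cite{Mo}. The Lie algebra of $G$ has no nonzero nilpotent elements. By the claim, $K=\{h\in G:\lambda(h)=\pm1\}$ is compact. Moreover, the identity component of $G$ is the almost direct product of a compact group and a connected split torus, which is normal in $G$. By the claim, $\lambda$ is injective on this torus. So the torus is the group of dilations, and it is central in $G$. Thus $G=K\times\R^+$.

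The elements of $K$ commute with dilations and preserve $Q_0$. Since all $\mu_j\le1$, they have the stated form. Averaging over $K$ gives a weighted homogeneous change of coordinates which makes $G$ linear.

Finally, an automorphism with trivial 1-jet is unipotent, so it lies in $U$. By \eqref{heis}, the elements of $\mathcal N_m$ with trivial 1-jet are the maps $n_{0,d}$. Their 2-jets determine $d$.
\end{proof}

For $n=1$ the circular models are the hypersurfaces $v=|z|^k$, and we recover the linearity result of \cite{Ko}, in convergent coordinates. For $n\ge2$, D'Angelo type cannot be replaced by Bloom--Graham type, even for holomorphically nondegenerate $M$. Indeed, $v=\operatorname{Re}(z_1\bar z_2^{\,l})$ admits the automorphisms $(z_1+itz_2^l,z_2,w)$, whose $(l-1)$-jets are trivial (see \cite{KM1}).

\section{Domains with noncompact automorphism group}

In this section $\Omega\subset\C^{n+1}$ is a bounded pseudoconvex domain with real analytic boundary $M$.

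\begin{prop}\label{glob}
If $\Aut(\Omega)$ is not compact, then $\Omega$ is biholomorphic to
\[
\{(z,w):|w|^2+P(z,\bar z)<1\},
\]
where $P$ is circular and positive for $z\ne0$.
\end{prop}

Recall that $M$ contains no complex curves \cite{DF1}, and that every automorphism of $\Omega$ extends holomorphically to a neighbourhood of $\overline\Omega$ \cite{DF2}. By H. Cartan's theorem, every sequence in $\Aut(\Omega)$ has a subsequence which converges either in $\Aut(\Omega)$ or, locally uniformly, to a point of $M$. We first pass from the local classification to a global one by a scaling argument.

\begin{lem}\label{ext}
Suppose that $\phi_j\in\Aut(\Omega)$ fix a point $p\in M$ and have no subsequence converging in $\Aut(\Omega)$. Then their germs at $p$ have no convergent subsequence. Moreover, $(M,p)$ is equivalent to a model $M_P$, which is circular in class (3), and $\Omega$ is biholomorphic to $\Omega_P=\{v>P\}$.
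\end{lem}

\begin{proof}
If a subsequence of the germs converged, then by (A) it would converge on a fixed neighbourhood of $p$. For $q\in\Omega$ near $p$, the points $\phi_j(q)$ would then converge in $\Omega$, contrary to Cartan's theorem.

So $(M,p)$ is in class (2) or (3). Let $\psi$ be a local biholomorphism taking $(\Omega,p)$ to $(\Omega_P,0)$. In class (3), pseudoconvexity gives $P\ge0$, and we take $P$ as in \eqref{circ}. By Proposition \ref{main},
\[
g_j=\psi\phi_j\psi^{-1}=k_j\,\delta_{r_j}\,n_{c_j,d_j},\qquad k_j\in K,
\]
where $c_j=d_j=0$ in class (2). Each $g_j$ extends to an automorphism of $\Omega_P$, since in class (3) the function $\Delta$ has no zeros on this simply connected domain. Put $\nu_j=1+|c_j|^2+|d_j|$. After passing to a subsequence, either $r_j^2/\nu_j\to0$ or $r_j\to\infty$.

Let $\sigma=\{(0,iy):0\le y\le y_0\}$, with $y_0\le1$ small. On $\sigma$ we have $\Delta=1+(|c|^2-id)y$. So on $\sigma$ the $w$-component of $g_j$ is at most $2r_j^2/\nu_j$ in modulus, and that of $g_j^{-1}$ is at most $r_j^{-2}$. Replacing $\phi_j$ by $\phi_j^{-1}$ if necessary, we may assume that the $w$-component of $g_j$ tends to $0$ uniformly on $\sigma$.

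Then $g_j\to0$ uniformly on $\sigma$ and locally uniformly on $\Omega_P$. This is clear in class (2). In class (3), the $w$-components map $\Omega_P$ into the upper half plane, so they tend to $0$ locally uniformly, and the inequality $P\le v$ controls the other components.

For large $j$, the identity $\phi_j=\psi^{-1}g_j\psi$ therefore continues along $\psi^{-1}(\sigma)$ to a neighbourhood of $q=\psi^{-1}(0,iy_0)$. Hence $\phi_j(q)\to p$, and $\phi_j\to p$ locally uniformly. On any relatively compact subdomain of $\Omega$ containing $q$, the map $g_j^{-1}\psi\phi_j$ is defined for large $j$, and it equals $\psi$ near $q$. These maps patch together to a holomorphic map $\Omega\to\Omega_P$. In the same way, the maps $\phi_j^{-1}\psi^{-1}g_j$ give its inverse.
\end{proof}

\begin{proof}[Proof of Proposition \ref{glob}]
We first show that $\Omega$ is biholomorphic to a domain $\{v>P\}$ with $P$ a weighted homogeneous polynomial. If the orbits of $\Aut(\Omega)$ accumulate at two or more boundary points, this is \cite[Theorem 1.2(1)]{Z}. Otherwise there is exactly one accumulation point. It is fixed by every automorphism, and Lemma \ref{ext} applies.

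The translations $w\mapsto w+s$ and a dilation now give a closed noncompact subgroup $\{T_s\}\subset\Aut(\Omega)$, and an automorphism $\delta$ with $\delta T_s\delta^{-1}=T_{2s}$. Let $p\in M$ be the limit of a subsequence of $T_j$, $j\in\mathbb N$. Along this subsequence, $T_1(p)=\lim T_j(T_1q)=p$ for any $q\in\Omega$.

Let $\omega$ be an eigenvalue of $dT_1(p)$. The map $T_1=\delta^{-k}T_{2^k}\delta^k$ fixes $\delta^{-k}(p)$, and its differential there has the eigenvalue $\omega^{2^k}$. Since $dT_{1}$ and $dT_{-1}$ are bounded on $M$, we must have $|\omega|=1$.

Apply Lemma \ref{ext} to the sequence $T_j$ at $p$. If $(M,p)$ were in class (2), the germs of the $T_j$ would lie in the compact group $K$, which the lemma excludes. So $(M,p)$ is in class (3), and $\Omega$ is biholomorphic to $\Omega_P$ with $P$ circular and positive for $z\ne0$. The Cayley transform
\[
z_j\mapsto z_j\Bigl(\frac{2}{w+i}\Bigr)^{\mu_j},\qquad w\mapsto\frac{w-i}{w+i}
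\]
maps $\Omega_P$ onto $\{|w|^2+P<1\}$.
\end{proof}

\begin{thebibliography}{BER2}
\bibitem[BER1]{BER1} M. S. Baouendi, P. Ebenfelt, L. P. Rothschild, \emph{Real Submanifolds in Complex Space and Their Mappings}, Princeton Univ. Press, 1999.
\bibitem[BER2]{BER2} M. S. Baouendi, P. Ebenfelt, L. P. Rothschild, Convergence and finite determination of formal CR mappings, J. Amer. Math. Soc. 13 (2000).
\bibitem[BP1]{BP1} E. Bedford, S. Pinchuk, Domains in $\C^2$ with noncompact groups of holomorphic automorphisms, Mat. Sb. 135 (1988).
\bibitem[BP2]{BP2} E. Bedford, S. Pinchuk, Domains in $\C^{n+1}$ with noncompact automorphism group, J. Geom. Anal. 1 (1991).
\bibitem[BP3]{BP3} E. Bedford, S. Pinchuk, Convex domains with noncompact groups of automorphisms, Mat. Sb. 185 (1994).
\bibitem[B]{B} V. K. Beloshapka, On the dimension of the group of automorphisms of an analytic hypersurface, Izv. Akad. Nauk SSSR Ser. Mat. 43 (1979).
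\bibitem[CM]{CM} S. S. Chern, J. Moser, Real hypersurfaces in complex manifolds, Acta Math. 133 (1974).
\bibitem[DA]{DA} J. P. D'Angelo, \emph{Several Complex Variables and the Geometry of Real Hypersurfaces}, CRC Press, 1993.
\bibitem[DF1]{DF1} K. Diederich, J. E. Forn\ae ss, Pseudoconvex domains with real-analytic boundary, Ann. of Math. 107 (1978).
\bibitem[DF2]{DF2} K. Diederich, J. E. Forn\ae ss, Proper holomorphic mappings between real-analytic pseudoconvex domains in $\C^n$, Math. Ann. 282 (1988).
\bibitem[ELZ]{ELZ} P. Ebenfelt, B. Lamel, D. Zaitsev, Finite jet determination of local analytic CR automorphisms and their parametrization by 2-jets in the finite type case, Geom. Funct. Anal. 13 (2003).
\bibitem[IK]{IK} A. V. Isaev, S. G. Krantz, Domains with non-compact automorphism group: a survey, Adv. Math. 146 (1999).
\bibitem[KK]{KK} S.-Y. Kim, M. Kol\'a\v r, Infinitesimal symmetries of weakly pseudoconvex manifolds, arXiv:1905.06456.
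\bibitem[Ko]{Ko} M. Kol\'a\v r, Local symmetries of finite type hypersurfaces in $\C^2$, arXiv:math/0609348.
\bibitem[KM1]{KM1} M. Kol\'a\v r, F. Meylan, Higher order symmetries of real hypersurfaces in $\C^3$, arXiv:1508.02260.
\bibitem[KM2]{KM2} M. Kol\'a\v r, F. Meylan, Nonlinearizable CR automorphisms for polynomial models in $\C^N$, arXiv:2004.13516.
\bibitem[KMZ]{KMZ} M. Kol\'a\v r, F. Meylan, D. Zaitsev, Chern--Moser operators and polynomial models in CR geometry, Adv. Math. 263 (2014).
\bibitem[KL]{KL} N. G. Kruzhilin, A. V. Loboda, Linearization of local automorphisms of pseudoconvex surfaces, Dokl. Akad. Nauk SSSR 271 (1983).
\bibitem[LM]{LM} B. Lamel, N. Mir, Parametrization of local CR automorphisms by finite jets and applications, J. Amer. Math. Soc. 20 (2007).
\bibitem[L]{L} A. V. Loboda, On local automorphisms of real-analytic hypersurfaces, Izv. Akad. Nauk SSSR Ser. Mat. 45 (1981).
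\bibitem[Mo]{Mo} G. D. Mostow, Fully reducible subgroups of algebraic groups, Amer. J. Math. 78 (1956).
\bibitem[Z]{Z} A. Zimmer, The automorphism group and limit set of a bounded domain I: the finite type case, Adv. Math. 366 (2020), arXiv:1712.10249.
\end{thebibliography}
\end{document}
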